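\documentclass[english]{article}
\usepackage[bmargin=3.8cm]{geometry}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\su}{\subseteq}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\ba}{\mathbf{a}}

\begin{document}
\title{On the size of non-binary linear codes\\ with fixed even minimum distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $q$ be a fixed prime power and $t$ a fixed positive integer. By the Hamming bound, a code in $\F_q^n$ with minimum distance $2t+2$ has $O(q^n/n^t)$ words. Binary BCH codes attain this bound, and it is an old problem whether linear codes over larger fields can reach the same exponent $t$. The answer was known only for $t=1$, where it follows from the cap set theorem.

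We show that the answer is negative for all $q\geq 3$ and all $t$. Every linear, or just additive, code in $\F_q^n$ with minimum distance $2t+2$ has $O(q^n/n^{t+c})$ words, where $c>0$ depends only on $t$ and on the characteristic. For $t\geq 2$, the only previous improvement of the order of magnitude was by a factor $o(1)$, for distance $6$. We also obtain power savings for generalized caps, for quantum stabilizer codes, and for Sidon sets and $B_t$-sets without solutions in distinct variables to certain linear equations.

The proof starts from an idea of Sauermann, who combined the distinctness of partial sums of degenerate solutions with the multi-colored sum-free theorem. We apply the Croot-Lev-Pach polynomial method to the partial sums themselves.
\end{abstract}

\section{Introduction}

How many parity checks does a long linear code over $\F_q$ need in order to have minimum distance $d$? We consider this question for fixed $q$ and $d$ and large length $n$. Let $t=\lfloor (d-1)/2\rfloor$. The balls of radius $t$ around the words of a code $\C\su\F_q^n$ with minimum distance $d$ are disjoint. This gives the Hamming bound \cite{hamming} from 1950,
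\begin{equation}\label{eq-hamming}
|\C|=O(q^n/n^t).
\end{equation}
Equivalently, the \emph{redundancy} $n-\log_q|\C|$ is at least $t\log_q n-O(1)$. For $q=2$, BCH codes and their extensions attain (\ref{eq-hamming}) for every $d$ (see \cite{macwilliamssloane}). Linear codes also attain it for $d=3$ and all $q$, and for $d=5$ and $q\in\{3,4\}$. In general, however, it is a long-standing open problem whether $t$ is the correct exponent for non-binary codes. Yekhanin and Dumer \cite{yekhanindumer} give an account of the history.

For $d=4$, linear codes correspond to caps, that is, to sets with no three collinear points. In this case the theorem of Ellenberg and Gijswijt \cite{ellengijs}, which is based on the polynomial method of Croot, Lev and Pach \cite{crootlevpach}, shows that linear codes over $\F_q$ do not reach the exponent $t=1$ for any $q\geq 3$. For example, ternary linear codes with distance $4$ have redundancy at least $1.084\log_3 n-O(1)$ (see \cite[Section 2.2]{yekhanin}).

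Bennett \cite{bennett} applied the polynomial method to larger distances, in the language of generalized caps. However, Tait and Won \cite{taitwon} showed that the counting argument behind (\ref{eq-hamming}) gives substantially better bounds. Later, Haymaker, Tait and Timmons \cite{htt} proved that linear codes with distance $6$ have size $o(q^n/n^2)$ when $q\geq 7$ is odd. Their proof rests on the sparse regularity method of Conlon, Fox, Sudakov and Zhao \cite{cfsz} and does not change the exponent. To our knowledge, the exponent in (\ref{eq-hamming}) has not been improved for linear codes for any $d\geq 5$ and any $q$.

Our main result improves this exponent for every even distance and every $q\geq 3$. Thus, for even $d\geq 4$, linear codes reach the exponent of the Hamming bound if and only if $q=2$. The result holds for all \emph{additive} codes, that is, for all additive subgroups of $\F_q^n$.

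\begin{theorem}\label{thm-main}
For every prime $p$ and every positive integer $t$, there is a constant $\rho_{p,t}>t$ with the following property. If $q\geq 3$ is a power of $p$ and $\C\su\F_q^n$ is an additive code with minimum distance at least $2t+2$, then
\[|\C|\leq q^n\cdot\left(\frac{4t}{n}\right)^{\rho_{p,t}}.\]
\end{theorem}

The constant $\rho_{p,t}$ is defined in (\ref{eq-def-rho}) below. For $t=1$ it is the exponent given by the Ellenberg-Gijswijt bound over $\F_p$. For distance $6$ we have $\rho_{2,2}>2.017$ and $\rho_{3,2}>2.014$. In the other direction, there are linear codes with distance $6$ and redundancy $(3+o(1))\log_q n$ for all $q$, and $(2.5+o(1))\log_3 n$ for $q=3$ (see \cite{dumer,yekhanindumer}). We do not determine the optimal exponent.

A set $A\su\F_q^r$ is called \emph{$m$-general} if all its subsets of size at most $m$ are affinely independent. Tait and Won \cite{taitwon} proved that such a set has size $O(q^{r/\lfloor m/2\rfloor})$. The vectors $(1,a)$ for $a\in A$ are the columns of a parity check matrix of a code with length $|A|$, redundancy at most $r+1$ and minimum distance at least $m+1$. So Theorem \ref{thm-main} improves their bound by an exponential factor for all odd $m$.

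\begin{corollary}\label{coro-caps}
Let $q\geq 3$ be a power of the prime $p$. Then every $(2t+1)$-general set in $\F_q^r$ has size at most $4t\cdot q^{(r+1)/\rho_{p,t}}$. In particular, $5$-general sets in $\F_3^r$ have size $O(3^{0.497r})$.
\end{corollary}

Since the theorem covers additive codes, it also applies to quantum stabilizer codes. Here the quantum Hamming bound has the form $n-k\geq t\log_q n-O(1)$, and the improvement includes the case $q=2$ of qubits.

\begin{corollary}\label{coro-quantum}
Fix a power $q$ of the prime $p$ and a positive integer $t$. Then every $[[n,k,d]]_q$ stabilizer code with $d\geq 2t+2$, degenerate or not, satisfies $n-k\geq \rho_{p,t}\log_q n-O(1)$.
\end{corollary}

Theorem \ref{thm-main} says that an additive code which corrects $t$ errors and comes close to the Hamming bound must contain a word of weight $2t+1$. There are at most $O(n^{t+1})$ such words, since two of them cannot agree in $t+1$ non-zero entries. We show that their number is always close to this maximum.

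\begin{theorem}\label{thm-count}
Fix a prime power $q\geq 3$, a positive integer $t$ and $\eta>0$. Then there is $\eps>0$ such that the following holds for all large $n$. Every additive code $\C\su\F_q^n$ with minimum distance at least $2t+1$ and $|\C|\geq q^n/n^{t+\eps}$ contains at least $n^{t+1-\eta}$ words of weight $2t+1$.
\end{theorem}

The same counting argument finds solutions in distinct variables to a single equation. Let us call $A\su\F_q^r$ a \emph{$B_t$-set} if in every solution of $a_1+\dots+a_t=b_1+\dots+b_t$ in $A$, each vector occurs equally often on the two sides modulo the characteristic $p$. For $p>t$ this is the usual notion, and $B_2$-sets are also called Sidon sets. Every $B_t$-set has size $O(q^{r/t})$.

\begin{theorem}\label{thm-distinct}
Fix a prime power $q$, integers $t\geq 2$ and $k\geq 2t+1$, and non-zero $c_1,\dots,c_k\in\F_q$. Suppose that $\{1,\dots,k\}$ has a partition into $t$ non-empty classes, on each of which the $c_i$ sum to zero. Then there is $c>0$ such that every $B_t$-set $A\su\F_q^r$ without distinct $a_1,\dots,a_k\in A$ satisfying $c_1a_1+\dots+c_ka_k=0$ has size $O(q^{(1/t-c)r})$.
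\end{theorem}

In the integers, Conlon, Fox, Sudakov and Zhao \cite{cfsz} and Prendiville \cite{prendiville} proved that a Sidon set in $\{1,\dots,N\}$ which avoids a translation-invariant equation in at least five variables has size $o(\sqrt N)$. Tung \cite{tung} studied the corresponding question for $B_t$-sets. In $\F_q^r$, Jing, Pohoata and Xu \cite{jpx} saved a power of $r$ for Sidon sets. Theorem \ref{thm-distinct} saves a power of $q^r$, but it needs an additional assumption on the coefficients. For $t=2$ and $p\geq 5$, it applies for example to the equation $a_1+a_2+2a_3=a_4+3a_5$ from \cite{cfsz}.

Our starting point is Sauermann's work \cite{sauermann} on subsets of $\F_p^n$ without $p$ distinct elements summing to zero. She observed that if all solutions of an equation are degenerate in a prescribed way, then certain partial sums of the solutions are distinct. She used this to bound the number of pairs that extend to a solution, and then extracted a multi-colored sum-free set. For codes, counting the distinct partial sums just gives the Hamming bound. Our new step is to let these partial sums form two of the three colors of a sum-free configuration. The third color is then far smaller than the other two, but it is still large enough for the polynomial method to save a power.

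\textit{Organization.} Section \ref{sect-overview} defines the constants $\rho_{p,t}$, states two propositions and explains how they are used. The propositions are proved in Sections \ref{sect-proof-sumfree} and \ref{sect-proof-removal}. Section \ref{sect-proof-codes} contains the proofs of the results on codes, and Section \ref{sect-proof-distinct} the proof of Theorem \ref{thm-distinct}. We discuss limitations and open questions in Section \ref{sect-concluding}.

\section{Proof Overview}\label{sect-overview}

Fix a prime $p$. For $0\leq\theta\leq 1/2$, define
\[h(\theta)=\inf_{0<\xi\leq 1}\ \log_p\frac{1+\xi+\dots+\xi^{p-1}}{\xi^{(p-1)\theta}}.\]
As an infimum of affine functions of $\theta$, the function $h$ is concave and upper semicontinuous, and hence continuous. We have $h(0)=0$, and $h(1/2)=1$ by the AM-GM inequality. For $\theta<1/2$ we have $h(\theta)<1$, because the fraction has value $p$ and positive derivative at $\xi=1$. By concavity, $h$ is therefore strictly increasing.

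It follows that for every positive integer $t$ there is a unique $\theta_t\in(0,1/2)$ with $t\cdot h(\theta_t)=h((1-\theta_t)/2)$. We set
\begin{equation}\label{eq-def-rho}
\rho_{p,t}=\frac{1}{h(\theta_t)}=\frac{t}{h((1-\theta_t)/2)}>t.
\end{equation}
By monotonicity, $\rho_{p,t}\geq\min\{1/h(\theta),\,t/h((1-\theta)/2)\}$ for all $0<\theta\leq 1/2$. For $p=2$ we have $h(0.1086)<0.4957$ and $h(0.4457)<0.9915$. For $p=3$ we have $h(0.1025)<0.4953$ and $h(0.44875)<0.9929$, as one sees by taking $\xi=0.18$ and $\xi=0.857$. This gives the numerical values in the introduction.

A \emph{triangle} in $\F_p^r$ is a triple $(x,y,z)$ of vectors with $x+y+z=0$. We will work with collections of triangles in which the third entry is allowed to repeat.

\begin{definition}
Let $K$ be a positive integer. A \emph{$K$-matching} of size $L$ is a collection of triangles $(x_i,y_i,z_i)_{i=1}^L$ such that $x_1,\dots,x_L$ are distinct, $y_1,\dots,y_L$ are distinct, and no vector occurs more than $K$ times among $z_1,\dots,z_L$. A pair $(i,j)$ with $i\neq j$ is \emph{extendable} if $x_i+y_j+z_k=0$ for some $k$. The $K$-matching is \emph{sum-free} if it has no extendable pair.
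\end{definition}

A sum-free $1$-matching is the same as a $3$-colored sum-free set. For $K=1$ and $\theta=1/3$, the next proposition is the $3$-colored sum-free theorem of Blasiak et al.\ \cite{blasiaketal}.

\begin{proposition}\label{propo-sumfree}
Let $N=p^r$ and $0\leq\theta\leq 1/2$. Then the size $L$ of any sum-free $K$-matching in $\F_p^r$ satisfies
\[L\leq K\cdot N^{h(\theta)}+2N^{h((1-\theta)/2)}.\]
\end{proposition}

The proof is the argument of Ellenberg and Gijswijt \cite{ellengijs} with unequal degree thresholds, which also appear in the work of Sawin and Tao \cite{sawintao}. What matters for us is that $\theta$ may be small. If $L/K$ is at least a fixed positive power of $N$, however small, then $L$ is smaller than $N$ by a power of $N$.

To prove Theorem \ref{thm-main}, we construct a sum-free $K$-matching in the quotient $\F_q^n/\C$. Its first two entries are images of words of weight $t$, and its third entry is the image of a word of weight $1$. An extendable pair would give a non-zero codeword of weight at most $2t+1$. Here $L$ has order $n^t$ and $L/K$ has order $n$, so Proposition \ref{propo-sumfree} forces the quotient to be polynomially larger than $n^t$. Words of weights $t$, $t$ and $1$ can only sum to zero if $q\geq 3$, and this is where the binary case differs.

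For Theorems \ref{thm-count} and \ref{thm-distinct}, we need many extendable pairs rather than one.

\begin{proposition}\label{propo-removal}
For every $\eta>0$ there are $0<\eps<1$ and $N_0$, depending only on $p$ and $\eta$, such that the following holds whenever $N=p^r\geq N_0$. Consider a $K$-matching in $\F_p^r$ of size $L\geq N^{1-\eps}$, and let $X$, $Y$ and $Z$ be the sets of its first, second and third entries. Then $X\times Y\times Z$ contains at least $N^{-\eta}L^2/K$ triangles.
\end{proposition}

As in \cite{sauermann}, the plan is to show that if few pairs are extendable, then one can pass to a large sum-free configuration. We must also shrink the ambient space while doing so. For this we adapt the deletion and subspace sampling arguments of Fox and Lov\'asz \cite{foxlovasz}, whose triangle removal lemma contains the case $K=1$.

\section{Proof of Proposition \ref{propo-sumfree}}\label{sect-proof-sumfree}

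Call a monomial in $r$ variables \emph{reduced} if all its exponents are at most $p-1$. The reduced monomials form a basis of the space of functions $\F_p^r\to\F_p$. For $0\leq\tau\leq 1/2$, at most $N^{h(\tau)}$ of them have degree at most $\tau(p-1)r$. Indeed, for $0<\xi\leq 1$, each such monomial contributes at least $1$ to the expansion of $(1+\xi+\dots+\xi^{p-1})^r\xi^{-\tau(p-1)r}$.

Let $(x_i,y_i,z_i)_{i=1}^L$ be a sum-free $K$-matching, and let $Z=\{z_1,\dots,z_L\}$.

\begin{lemma}\label{lem-polynomial}
There is a linear combination $f$ of reduced monomials of degree at most $(1-\theta)(p-1)r$ which vanishes outside $-Z$ and has at most $N^{h(\theta)}$ zeros in $-Z$.
\end{lemma}
\begin{proof}
Let $V$ be the span of these monomials. Replacing every exponent $e$ by $p-1-e$ maps the remaining reduced monomials injectively to reduced monomials of degree less than $\theta(p-1)r$. So $V$ has codimension at most $N^{h(\theta)}$ in the space of all functions. Hence the subspace $W\su V$ of functions vanishing outside $-Z$ satisfies $\dim W\geq |Z|-N^{h(\theta)}$.

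The evaluations at the points of $-Z$ span the dual space of $W$, so some $\dim W$ of them form a basis of it. Take $f\in W$ with value $1$ at each of the corresponding points.
\end{proof}

Consider the $L\times L$ matrix with entries $f(x_i+y_j)$. For $i\neq j$ the pair $(i,j)$ is not extendable, so $x_i+y_j\notin -Z$ and the entry is zero. The $i$-th diagonal entry is $f(-z_i)$, which vanishes for at most $K\cdot N^{h(\theta)}$ indices $i$. Thus, the matrix has rank at least $L-K\cdot N^{h(\theta)}$.

We bound the rank from above as in \cite{crootlevpach}. In the expansion of $f(x+y)$, every term is a multiple of a product of a reduced monomial in $x$ and a reduced monomial in $y$. One of these two has degree at most $(1-\theta)(p-1)r/2$. Grouping the terms according to this factor, we write $f(x+y)$ as a sum of at most $2N^{h((1-\theta)/2)}$ products of a function of $x$ and a function of $y$. So the rank is at most $2N^{h((1-\theta)/2)}$. Comparing the two bounds proves Proposition \ref{propo-sumfree}.

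\section{Proof of Proposition \ref{propo-removal}}\label{sect-proof-removal}

We may assume that $\eta\leq 1$. Choose $0<\theta\leq 1/2$ with $h(\theta)\leq\eta/4$, and set
\[\delta=1-h((1-\theta)/2)>0,\qquad \eps=\eta\delta/4,\qquad \lambda=5\ln N.\]
We assume throughout that $N$ is large in terms of $p$ and $\eta$. Note that $L\leq N$, since the first entries of a $K$-matching are distinct. If $K>L/4$, then $N^{-\eta}L^2/K\leq L$, and the triangles of the $K$-matching already suffice. So let us assume that $K\leq L/4$.

We first remove the elements lying in too many triangles. Here we treat $X$, $Y$ and $Z$ as three separate sets, so an element of $X$ lies in a triangle only if it is its first entry, and so on.

\begin{lemma}\label{lem-cleaning}
There are subsets $X'\su X$, $Y'\su Y$ and $Z'\su Z$ such that $X'\times Y'\times Z'$ contains $T\geq L/2$ triangles, each element of $X'$ or $Y'$ lies in at most $\lambda T/L$ of them, and each element of $Z'$ lies in at most $K\lambda T/L$ of them.
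\end{lemma}
\begin{proof}
Give weight $1/L$ to each element of $X$ and of $Y$, and weight $K/L$ to each element of $Z$. As long as some element of weight $w$ lies in more than a $\lambda w$-fraction of the remaining triangles, delete it. Such a step multiplies the number of triangles by at most $1-\lambda w\leq e^{-\lambda w}$, and it destroys at most $wL$ triangles of the given $K$-matching. So once elements of total weight $\omega$ have been deleted, the number $T$ of remaining triangles satisfies
\[(1-\omega)L\leq T\leq N^2e^{-\lambda\omega}.\]
Suppose that $\omega$ reaches $1/2$ at some point. All weights are at most $1/4$, so at the first such moment we have $\omega<3/4$. Then $0<T\leq N^{-1/2}$, which is impossible for an integer $T$. Hence the process stops with $\omega<1/2$, and the remaining sets have the required properties.
\end{proof}

Fix $X'$, $Y'$, $Z'$ and $T$ as in the lemma, and let $\Delta=\lambda T/L\geq 1$. Let $s$ be the positive integer with $8\Delta\leq p^s<8p\Delta$.

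\begin{lemma}\label{lem-sampling}
If $s\leq r$, then there is a sum-free $K$-matching in $\F_p^{r-s}$ of size at least $T/(2p^{2s})$.
\end{lemma}
\begin{proof}
Choose a subspace $U\su\F_p^r$ of codimension $s$ and two vectors $a,b\in\F_p^r$, all uniformly and independently at random. Say that a triangle $(x,y,z)\in X'\times Y'\times Z'$ \emph{survives} if $x\in a+U$ and $y\in b+U$. For every fixed $U$, this has probability $p^{-2s}$. In particular, conditioned on $(x,y,z)$ surviving, $U$ is still uniformly distributed.

Let us condition on this event. Any other triangle that agrees with $(x,y,z)$ in one position differs from it by a permutation of $(0,v,-v)$ for some $v\neq 0$. It survives only if $v\in U$, which has probability $(p^{r-s}-1)/(p^r-1)\leq p^{-s}\leq 1/(8\Delta)$. So the expected numbers of other surviving triangles with the same first, second and third entry are at most $1/8$, $1/8$ and $K/8$, respectively.

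Call a surviving triangle \emph{good} if no other surviving triangle has the same first entry or the same second entry, and fewer than $K$ others have the same third entry. By Markov's inequality, a triangle that survives is good with conditional probability at least $5/8$. Hence we can fix $U$, $a$ and $b$ such that there are at least $T/(2p^{2s})$ good triangles $(x_i,y_i,z_i)$.

By definition, the good triangles form a $K$-matching. If $x_i+y_j+z_k=0$, then $(x_i,y_j,z_k)$ is a surviving triangle with first entry $x_i$. It must therefore equal $(x_i,y_i,z_i)$, so $y_j=y_i$ and $j=i$. Thus, the $K$-matching is sum-free. Adding $(-a,-b,a+b)$ to every good triangle moves it into $U\cong\F_p^{r-s}$ and preserves these properties.
\end{proof}

We claim that $p^s>N^{-\eta/2}L/K$. Suppose not. Then $M=p^{r-s}$ satisfies $N^{\eta/2}\leq M\leq N$, and in particular $s\leq r$. Lemma \ref{lem-sampling} gives a sum-free $K$-matching in $\F_p^{r-s}$ of size at least
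\[\frac{T}{2p^{2s}}=\frac{\Delta L}{2\lambda p^{2s}}\geq\frac{L}{16p\lambda\cdot p^s}.\]
Applying Proposition \ref{propo-sumfree} and multiplying by $p^s$, we obtain
\[\frac{L}{16p\lambda}\leq Kp^sM^{h(\theta)}+2NM^{-\delta}\leq LN^{-\eta/4}+2N^{1-2\eps}\leq L\left(N^{-\eta/4}+2N^{-\eps}\right).\]
As $\lambda=5\ln N$, this is false for large $N$, which proves the claim. Consequently,
\[T=\frac{\Delta L}{\lambda}>\frac{p^sL}{8p\lambda}>\frac{N^{-\eta/2}}{8p\lambda}\cdot\frac{L^2}{K}\geq N^{-\eta}\cdot\frac{L^2}{K},\]
and Proposition \ref{propo-removal} follows.

\section{Proofs of Theorems \ref{thm-main} and \ref{thm-count}}\label{sect-proof-codes}

Let $q\geq 3$ be a power of $p$, and let $\C\su\F_q^n$ be an additive code with minimum distance at least $2t+1$. Theorem \ref{thm-main} is trivial for $n<t$, so we assume that $n\geq t$. The quotient $\F_q^n/\C$ is a vector space over $\F_p$, which we identify with $\F_p^r$. It has $N=p^r=q^n/|\C|$ elements. Let $\sigma\colon\F_q^n\to\F_p^r$ be the quotient map, and let $e_1,\dots,e_n$ be the standard basis of $\F_q^n$.

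Since $q\geq 3$, there are non-zero $\alpha,\beta,\gamma\in\F_q$ with $\alpha+\beta+\gamma=0$. Let $m=\lfloor n/t\rfloor$, and choose disjoint sets $I_1,\dots,I_t\su\{1,\dots,n\}$ of size $m$. For each $\bi=(i_1,\dots,i_t)\in I_1\times\dots\times I_t$, define
\[x_\bi=\sigma(\alpha e_{i_1}+e_{i_2}+\dots+e_{i_t}),\qquad y_\bi=\sigma(\beta e_{i_1}-e_{i_2}-\dots-e_{i_t}),\qquad z_\bi=\sigma(\gamma e_{i_1}).\]

\begin{lemma}\label{lem-code-matching}
The triples $(x_\bi,y_\bi,z_\bi)$ form an $m^{t-1}$-matching of size $m^t$. If $\C$ has $W$ words of weight $2t+1$, then at most $3\cdot 2^t\cdot W$ pairs $(\bi,\bj)$ are extendable.
\end{lemma}
\begin{proof}
Each triple is a triangle, because $\alpha+\beta+\gamma=0$. As $\C$ has no non-zero word of weight at most $2t$, the map $\sigma$ is injective on the words of weight at most $t$. So the $x_\bi$ are distinct, the $y_\bi$ are distinct, and $z_\bi$ determines $i_1$. This proves the first statement.

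Now suppose that $\bi\neq\bj$ and $x_\bi+y_\bj+z_\bk=0$. Then $\C$ contains the word
\[w=\alpha e_{i_1}+\beta e_{j_1}+\gamma e_{k_1}+\sum_{\ell=2}^t(e_{i_\ell}-e_{j_\ell}).\]
We claim that $w\neq 0$. If $i_\ell\neq j_\ell$ for some $\ell\geq 2$, then $w$ is non-zero in position $i_\ell$. Otherwise $i_1\neq j_1$. Then one of these two indices is also different from $k_1$, and $w$ has the entry $\alpha$ or $\beta$ in that position.

Hence $w$ has weight exactly $2t+1$, and the $2t+1$ indices above are distinct. So $w$ determines the set $\{i_1,j_1,k_1\}$ and the sets $\{i_\ell,j_\ell\}$ for $\ell\geq 2$. It therefore arises from at most $6\cdot 2^{t-1}$ pairs $(\bi,\bj)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Here $W=0$, so the matching in Lemma \ref{lem-code-matching} is sum-free. Let $R=N^{1/\rho_{p,t}}\geq 1$. By (\ref{eq-def-rho}), Proposition \ref{propo-sumfree} with $\theta=\theta_t$ gives
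\[m^t\leq m^{t-1}R+2R^t.\]
If $m>3R$, the right-hand side would be less than $m^t/3+2m^t/3$. Thus $m\leq 3R$, and so $n\leq t(m+1)\leq 4tR$. This means that $q^n/|\C|=N\geq (n/(4t))^{\rho_{p,t}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-count}]
We may assume that $\eta<1$. Let $\eps$ be given by Proposition \ref{propo-removal} with $\eta/(4t)$ in place of $\eta$. We have $m^t\leq N\leq n^{t+\eps}\leq n^{2t}$. Since $(t+\eps)(1-\eps)<t$, for large $n$ we have $m^t\geq N^{1-\eps}$ and $N\geq N_0$. So the proposition applies to the matching in Lemma \ref{lem-code-matching} and gives at least $n^{-\eta/2}m^{t+1}$ triangles. Apart from the $m^t$ triangles of the matching, these correspond to distinct extendable pairs. Hence, for large $n$,
\[W\geq\frac{n^{-\eta/2}m^{t+1}-m^t}{3\cdot 2^t}\geq n^{t+1-\eta}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-quantum}]
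We use the standard description of stabilizer codes \cite{crss,ketkar}. An $[[n,k,d]]_q$ stabilizer code gives additive codes $S\su S^\perp\su\F_{q^2}^n$ with $|S|=q^{n-k}$ and $|S^\perp|=q^{2n}/|S|$, such that every word of $S^\perp$ of weight less than $d$ lies in $S$.

Suppose that $n$ is large and $|S|<(n/(8t))^{\rho_{p,t}}$. Let $J$ be the union of the supports of the words of $S$ of weight at most $2t+1$. The $\F_p$-span of these words has a basis consisting of at most $\log_p|S|$ of them, so $|J|\leq(2t+1)\log_p|S|\leq n/2$. The words of $S^\perp$ that vanish on $J$ form an additive code of index at most $|S|$ in $\F_{q^2}^{n-|J|}$. This code has no non-zero word of weight at most $2t+1$. As $q^2\geq 3$, Theorem \ref{thm-main} gives $|S|\geq(n/(8t))^{\rho_{p,t}}$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm-distinct}}\label{sect-proof-distinct}

Suppose that the theorem is false. Then there is a sequence of $B_t$-sets $A\su\F_q^r$ without solutions in distinct variables, such that $N=q^r$ tends to infinity and $|A|\geq N^{1/t-o(1)}$. All sets and distributions in this section vary along this sequence, and the asymptotic notation refers to it. We will show that the equation has more solutions in $A$ than there can be solutions with a repeated variable.

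For non-zero $u_1,\dots,u_j\in\F_q$, let $\mu[u_1,\dots,u_j]$ be the distribution of $u_1a_1+\dots+u_ja_j$, where $a_1,\dots,a_j\in A$ are uniform and independent. The next lemma says that partial sums with at most $t$ terms rarely coincide.

\begin{lemma}\label{lem-energy}
For $1\leq j\leq t$, every distribution $\mu=\mu[u_1,\dots,u_j]$ satisfies $\sum_x\mu(x)^2=O(|A|^{-j})$.
\end{lemma}
\begin{proof}
Consider a solution of $a_1+\dots+a_j=b_1+\dots+b_j$ in $A$. Adding $t-j$ copies of an element of $A$ to both sides, we see from the $B_t$-property that no vector occurs exactly once among these $2j$ variables. So they take at most $j$ different values, and there are $O(|A|^j)$ solutions. This proves the lemma for $u_1=\dots=u_j=1$.

In general, for an additive character $\chi$ of $\F_q^r$ let $\phi_u(\chi)=|\mathbb{E}_{a\in A}\chi(ua)|$. By Parseval's identity and H\"older's inequality,
\[\sum_x\mu(x)^2=\mathbb{E}_\chi\prod_{\ell=1}^j\phi_{u_\ell}(\chi)^2\leq\prod_{\ell=1}^j\left(\mathbb{E}_\chi\,\phi_{u_\ell}(\chi)^{2j}\right)^{1/j}=\mathbb{E}_\chi\,\phi_1(\chi)^{2j}.\]
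In the last step we used that multiplication by $u_\ell$ permutes the characters. The right-hand side is the value of $\sum_x\mu(x)^2$ in the case $u_1=\dots=u_j=1$.
\end{proof}

For distributions $\mu$ and $\nu$ on $\F_q^r$, write $\mu\prec\nu$ if every sequence of sets $S$ with $\mu(S)\geq N^{-o(1)}$ also satisfies $\nu(S)\geq N^{-o(1)}$. This relation is reflexive and transitive.

Moreover, $\mu\prec\nu$ implies $\mu*\tau\prec\nu*\tau$ for every distribution $\tau$. To see this, suppose that $\kappa=(\mu*\tau)(S)\geq N^{-o(1)}$. The vectors $g$ with $\mu(S-g)\geq\kappa/2$ have total $\tau$-measure at least $\kappa/2$. Let $g_0$ minimize $\nu(S-g)$ among them. Then $(\nu*\tau)(S)\geq(\kappa/2)\cdot\nu(S-g_0)\geq N^{-o(1)}$.

Proposition \ref{propo-removal} now allows us to split one variable into two.

\begin{lemma}\label{lem-splitting}
Let $j\geq t$ be fixed, and let $u_1,\dots,u_j,v,w\in\F_q$ be non-zero with $u_1=v+w$. Then
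\[\mu[u_1,u_2,\dots,u_j]\prec\mu[v,w,u_2,\dots,u_j].\]
\end{lemma}
\begin{proof}
Since $\prec$ is preserved by convolution, we may assume that $j=t$. For $\ba=(a_1,\dots,a_t)\in A^t$, consider the triangle with entries
\[x_\ba=u_1a_1+\sum_{\ell=2}^tu_\ell a_\ell,\qquad y_\ba=-va_1-\sum_{\ell=2}^tu_\ell a_\ell,\qquad z_\ba=-wa_1.\]
Let $S$ satisfy $\mu[u_1,\dots,u_t](S)\geq N^{-o(1)}$. Then $P=\{\ba\in A^t: x_\ba\in S\}$ has size at least $N^{-o(1)}|A|^t$.

Join two distinct tuples $\ba,\ba'\in P$ by an edge if $x_\ba=x_{\ba'}$ or $y_\ba=y_{\ba'}$. By Lemma \ref{lem-energy}, this graph has $E=O(|A|^t)$ edges. By Tur\'an's theorem, it has an independent set of size
\[L\geq\frac{|P|^2}{|P|+2E}\geq N^{-o(1)}|A|^t\geq N^{1-o(1)}.\]
The corresponding triangles form an $|A|^{t-1}$-matching in $\F_q^r$, which we view as a vector space over $\F_p$. By Proposition \ref{propo-removal}, its entries form at least $N^{-o(1)}|A|^{t+1}$ triangles.

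Each of these triangles has the form $(x,y_\ba,-wa')$ with $x\in S$, $\ba\in A^t$ and $a'\in A$. This means that $va_1+wa'+u_2a_2+\dots+u_ta_t\in S$. Different triangles give different tuples $(\ba,a')\in A^{t+1}$, and therefore $\mu[v,w,u_2,\dots,u_t](S)\geq N^{-o(1)}$.
\end{proof}

Partition $\{1,\dots,k\}$ into as many non-empty classes as possible such that the $c_i$ sum to zero on each class. The number $g$ of classes is Ruzsa's genus of the equation \cite{ruzsa}, and $g\geq t$ by assumption. By maximality, the $c_i$ do not sum to zero on any non-empty proper subset of a class. After relabeling, we may assume that $1,\dots,g$ lie in different classes. Let
\[\mu=\mu[c_1,\dots,c_g]\qquad\text{and}\qquad\nu=\mu[-c_{g+1},\dots,-c_k].\]
For $\ell\leq g$, the coefficient $c_\ell$ is the sum of the $-c_i$ over the other indices $i$ in its class. We can split off these summands one at a time, and all coefficients arising along the way are non-zero. So repeated use of Lemma \ref{lem-splitting} gives $\mu\prec\nu$.

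Let $\kappa$ be a median of the random variable $\nu(x)$, where $x$ has distribution $\mu$. The set $S=\{x:\nu(x)\leq\kappa\}$ satisfies $\mu(S)\geq 1/2$, and hence $\kappa N\geq\nu(S)\geq N^{-o(1)}$. We also have $\nu(x)\geq\kappa$ with probability at least $1/2$. Thus, the number of solutions of $c_1a_1+\dots+c_ka_k=0$ in $A$ is
\begin{equation}\label{eq-many-solutions}
|A|^k\sum_x\mu(x)\nu(x)\geq|A|^k\cdot\frac{\kappa}{2}\geq|A|^kN^{-1-o(1)}\geq|A|^{k-t-o(1)}.
\end{equation}

It remains to count the solutions with $a_i=a_j$ for given $i\neq j$. Select $2t-1$ of the other $k-2$ variables. There are $|A|^{k-2t}$ ways to choose the common value of $a_i$ and $a_j$ together with the remaining unselected variables. For each such choice, divide the selected variables into two groups of sizes $t$ and $t-1$. By the Cauchy-Schwarz inequality and Lemma \ref{lem-energy}, the number of ways to complete the solution is at most
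\[|A|^{2t-1}\cdot O\left(|A|^{-t/2}\cdot|A|^{-(t-1)/2}\right)=O(|A|^{t-1/2}).\]
So only $O(|A|^{k-t-1/2})$ solutions have a repeated variable. By (\ref{eq-many-solutions}), the sets $A$ eventually contain a solution in distinct variables. This contradiction proves Theorem \ref{thm-distinct}.

\section{Concluding Remarks}\label{sect-concluding}

We have no reason to believe that the exponents $\rho_{p,t}$ are optimal. For ternary linear codes with distance $6$, the best possible exponent is now known to lie between $2.014$ and $2.5$. For fixed $p$, the difference $\rho_{p,t}-t$ has order $1/(t\log^2t)$ as $t$ grows. It would be interesting to know whether the true difference stays bounded away from zero.

Our argument does not improve the Hamming bound for odd distances. Any such improvement would have to depend on the parameters in a more delicate way, since the bound is attained for $d=3$, and for $d=5$ with $q\in\{3,4\}$.

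Theorem \ref{thm-main} does not extend to arbitrary codes, at least for $t=1$ (compare \cite{yekhanin}). Behrend's construction \cite{behrend} gives distinct positive integers $a_1,\dots,a_n\leq M=n^{1+o(1)}$ with no non-trivial solution to $\alpha a_i+\beta a_j=(\alpha+\beta)a_k$ for any integers $1\leq\alpha,\beta<q$. The words $x\in\{0,\dots,q-1\}^n$ with prescribed values of $\sum_i x_i$ modulo $3q$ and of $\sum_i a_ix_i$ modulo $3qM$ then form a code with minimum distance at least $4$. For a suitable choice of these values, it has at least $q^n/n^{1+o(1)}$ words. We do not know whether additivity is needed for $t\geq 2$.

In contrast to the setting of \cite{sauermann}, it is not enough in Theorem \ref{thm-main} to forbid only the relations between $2t+1$ distinct positions. For $n$ a large power of $2$, the $\F_4$-span of the extended binary Hamming code has $4^n/(4n^2)$ words, and none of them has weight $5$. Indeed, the support of each word is the union of the supports of two binary codewords $u$ and $v$. This union has even size if $u$ and $v$ are linearly dependent. Otherwise its size is half the sum of the weights of $u$, $v$ and $u+v$, and so it is at least $6$.

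Finally, it is natural to ask whether Theorem \ref{thm-distinct} holds whenever $c_1+\dots+c_k=0$, without the partition into $t$ classes. Our proof needs about $|A|^t$ trivial solutions to start from. It therefore says nothing about Sidon sets avoiding $a_1+a_2+a_3+a_4=4a_5$ in characteristic $p\geq 7$.

\begin{thebibliography}{99}

\bibitem{behrend} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. 32 (1946), 331--332.

\bibitem{bennett} M. Bennett, \emph{Bounds on sizes of generalized caps in $AG(n,q)$ via the Croot-Lev-Pach polynomial method}, J. Combin. Theory Ser. A 168 (2019). arXiv:1806.05303.

\bibitem{blasiaketal} J. Blasiak, T. Church, H. Cohn, J. A. Grochow, E. Naslund, W. F. Sawin, and C. Umans, \emph{On cap sets and the group-theoretic approach to matrix multiplication}, Discrete Anal. 2017, Paper No. 3.

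\bibitem{crss} A. R. Calderbank, E. M. Rains, P. W. Shor, and N. J. A. Sloane, \emph{Quantum error correction via codes over $GF(4)$}, IEEE Trans. Inform. Theory 44 (1998), 1369--1387.

\bibitem{cfsz} D. Conlon, J. Fox, B. Sudakov, and Y. Zhao, \emph{The regularity method for graphs with few 4-cycles}, J. London Math. Soc. 104 (2021), 2376--2401.

\bibitem{crootlevpach} E. Croot, V. F. Lev, and P. P. Pach, \emph{Progression-free sets in $\mathbb{Z}_4^n$ are exponentially small}, Ann. of Math. 185 (2017), 331--337.

\bibitem{dumer} I. Dumer, \emph{Nonbinary double-error-correcting codes designed by means of algebraic varieties}, IEEE Trans. Inform. Theory 41 (1995), 1657--1666.

\bibitem{ellengijs} J. S. Ellenberg and D. Gijswijt, \emph{On large subsets of $\F_q^n$ with no three-term arithmetic progression}, Ann. of Math. 185 (2017), 339--343.

\bibitem{foxlovasz} J. Fox and L. M. Lov\'asz, \emph{A tight bound for Green's arithmetic triangle removal lemma in vector spaces}, Adv. Math. 321 (2017), 287--297.

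\bibitem{hamming} R. W. Hamming, \emph{Error detecting and error correcting codes}, Bell System Tech. J. 29 (1950), 147--160.

\bibitem{htt} K. Haymaker, M. Tait, and C. Timmons, \emph{Hypergraphs of girth 5 and 6 and coding theory}, arXiv:2404.01839.

\bibitem{jpx} Y. Jing, C. Pohoata, and M. W. Xu, \emph{Roth-type theorems in $K_{s,t}$-free sets}, arXiv:2601.18738.

\bibitem{ketkar} A. Ketkar, A. Klappenecker, S. Kumar, and P. K. Sarvepalli, \emph{Nonbinary stabilizer codes over finite fields}, IEEE Trans. Inform. Theory 52 (2006), 4892--4914.

\bibitem{macwilliamssloane} F. J. MacWilliams and N. J. A. Sloane, \emph{The Theory of Error-Correcting Codes}, North-Holland, 1977.

\bibitem{prendiville} S. Prendiville, \emph{Solving equations in dense Sidon sets}, Math. Proc. Cambridge Philos. Soc. 173 (2022), 25--34.

\bibitem{ruzsa} I. Z. Ruzsa, \emph{Solving a linear equation in a set of integers I}, Acta Arith. 65 (1993), 259--282.

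\bibitem{sauermann} L. Sauermann, \emph{On the size of subsets of $\F_p^n$ without $p$ distinct elements summing to zero}, Israel J. Math. 243 (2021). arXiv:1904.09560.

\bibitem{sawintao} W. Sawin and T. Tao, \emph{Notes on the ``slice rank'' of tensors}, blog post, 2016.

\bibitem{taitwon} M. Tait and R. Won, \emph{Improved bounds on sizes of generalized caps in $AG(n,q)$}, SIAM J. Discrete Math. 35 (2021). arXiv:2002.09521.

\bibitem{tung} N. Tung, \emph{Linear equations and chromatic thresholds in $B_h$ sets}, arXiv:2606.30767.

\bibitem{yekhanin} S. Yekhanin, \emph{Nonlinear fixed-distance codes via real lifts of moment configurations}, arXiv:2610.19960.

\bibitem{yekhanindumer} S. Yekhanin and I. Dumer, \emph{Long nonbinary codes exceeding the Gilbert-Varshamov bound for any fixed distance}, IEEE Trans. Inform. Theory 50 (2004). arXiv:cs/0406039.

\end{thebibliography}

\end{document}
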